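# Reconstructing bounded-degree graphs from distance queries: almost linear, but not quasi-linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every connected $n$-vertex graph of bounded degree can be reconstructed deterministically with $n^{1+O(1/\log\log n)}$ distance queries. We also show that $n\cdot 2^{\Omega((\log n)^{1/4})}$ queries are necessary, even for randomized algorithms and maximum degree 3. The best previous bounds were $n^{4/3+o(1)}$ and $\Omega(n\log n)$. So the exponent of the problem is exactly 1, but $\tilde O(n)$ queries do not suffice. This answers the question of Kannan, Mathieu and Zhou in both its $n^{1+o(1)}$ and its $\tilde O(n)$ form.

## 1. Introduction

Let $G=(V,E)$ be an unknown connected, undirected, unweighted graph with $n$ vertices and maximum degree at most $\Delta$. An algorithm knows $V$ and $\Delta$, and may query the distance $d(u,v)$ between any two vertices. In *reconstruction* it must find $E$. In *verification* it must decide whether $G$ equals a given graph. The cost is the number of queries.

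### Previous results

For constant $\Delta$, the following was known.

* Kannan, Mathieu and Zhou [KMZ] gave a randomized reconstruction algorithm with $\tilde O(n^{3/2})$ queries. They showed that $n\cdot 2^{O(\sqrt{\log n\log\log n})}$ queries suffice for verification, and also for reconstruction with a stronger oracle that returns a shortest path. They asked whether a near-linear number of distance queries suffices for reconstruction.
* Mathieu and Zhou [MZ] proved that $\tilde O(n)=n\,\mathrm{polylog}\,n$ queries suffice for random regular graphs. They left open whether $\tilde O(n)$ queries suffice for all bounded-degree graphs.
* The best general upper bound is due to Buraczewski and Gawrychowski [BuG]: a randomized algorithm with $n^{4/3}(\Delta\log n)^{O(\log\log n)}$ queries.
* The best lower bound is $\Omega(n\log n)$, due to Bastide and Groenland [BaG].

### New results

**Theorem 1.** For $3\le\Delta\le\sqrt n$, a deterministic algorithm reconstructs every connected $n$-vertex graph of maximum degree at most $\Delta$ with
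$$n^{1+O(1/\log\log_\Delta n)}$$
distance queries. This is $n^{1+O(1/\log\log n)}$ for constant $\Delta$, and $n^{1+o(1)}$ whenever $\Delta=n^{o(1)}$.

**Theorem 2.** There is a constant $c>0$ such that the following holds for all large $n$. There are a connected $n$-vertex graph $G^*$ of maximum degree 3, and a random non-edge $e$ joining two vertices of degree 1, such that for every pair of vertices $x,y$,
$$\Pr_e\big[d_{G^*+e}(x,y)\ne d_{G^*}(x,y)\big]\le \frac1{n\,2^{c(\log n)^{1/4}}}.$$
Consequently, any randomized algorithm that reconstructs, or even verifies, connected graphs of maximum degree 3 with success probability $2/3$ needs at least $\frac13n\,2^{c(\log n)^{1/4}}$ queries in expectation on some input.

The lower bound also holds for a shortest-path oracle that breaks ties adversarially. Hence the upper bounds of [KMZ] for verification and for shortest-path queries have the correct form $n\cdot2^{(\log n)^{\Theta(1)}}$.

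Theorem 1 concerns query complexity only. One step of our algorithm enumerates all graphs consistent with the answers so far, so it takes exponential time. The algorithms of [KMZ] and [BuG] run in polynomial time.

### Notation and tools

Logarithms are base 2 unless indicated, and $B(v,\rho)$ is the closed ball of radius $\rho$ around $v$. Sections 2 and 3 are independent and have separate parameters. We use two inequalities of Hoeffding [H].

* **(H1)** Mark some elements of a finite set $S$, and let $S'$ be a uniformly random $m$-element subset. The marked fraction of $S'$ falls below that of $S$ by more than $\delta$ with probability at most $e^{-2\delta^2m}$.
* **(H2)** For independent uniform signs $\varepsilon_1,\dots,\varepsilon_t$, reals $|\delta_i|\le D$ and $x>0$, we have $\Pr[\sum_i\delta_i\varepsilon_i\le-x]\le e^{-x^2/(2tD^2)}$.

## 2. The upper bound

Call a vertex *solved* once the algorithm has determined all its neighbours.

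The Voronoi-cell method of [KMZ] covers the edges inside a set $U$ by smaller sets. Applying it recursively meets two obstacles, discussed in [BuG]: good centres for $U$ may be anywhere in the graph, and the neighbourhoods of the centres must be known.

We handle the first obstacle by choosing centres from *predicted* distances, with a global bound on the cost of wrong predictions. We handle the second by allowing centres only in a solved ball and weighting them by their distance from its root. The restricted recursion does not determine the edges, but it confines them to sets of small diameter. We then recurse on the diameter.

### 2.1 Parameters

Put $L=\log_\Delta n$ and $k=\lfloor\frac1{18}\log L\rfloor$. If $k=0$, querying all pairs proves Theorem 1. Otherwise put
$$\ell=64^k\le L^{1/3},\qquad s=\lceil n^{1/k}\rceil,\qquad \delta=\frac1{4s\lceil\log n\rceil}.$$
Call a quantity *small* if it is at most $n^{O(1/k)}$, with an absolute implied constant. The following quantities are small:

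* $s$ and $\delta^{-1}$;
* $\Delta^{k\ell}\le\Delta^{\ell^2}\le n^{L^{-1/3}}\le n^{1/k}$;
* $(O(\log n))^k$, because $k^2\log\log n=O(\log n)$.

We must show that the number of queries is $n$ times a small quantity.

### 2.2 Centres and predictions

The first lemma is the centre-selection argument of Thorup and Zwick [TZ]. We need the observation that it uses no metric property.

**Lemma 3.** Let $W,U\subseteq V$, let $r\in W$, and let $\phi:W\times U\to\mathbb R$ be any function. There is a set $A\subseteq W$ with $r\in A$ and $|A|=O(s\log n)$ such that every $c\in W$ satisfies
$$\Big|\big\{u\in U:\phi(c,u)<\min_{a\in A}\phi(a,u)\big\}\Big|\le\frac{|U|}{4s}.$$

*Proof.* Start with $A=\{r\}$, and let $W'$ be the set of $c$ violating the inequality. If $W'$ is nonempty, add $8s$ independent uniform elements of $W'$ to $A$. Let $c$ be one more independent uniform element of $W'$. For each $u$, by symmetry, $c$ has a strictly smaller value than all $8s$ samples with probability at most $1/(8s)$. By Markov's inequality, $c$ still violates the inequality with probability at most $1/2$.

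Enlarging $A$ creates no new violators, so some choice of samples halves $|W'|$. After at most $\log n+1$ rounds no violator remains. ∎

Our predictions come from the halving algorithm of online learning (see [Li]). Let $\mathcal H$ be the set of connected graphs on $V$ with maximum degree at most $\Delta$ that agree with all answers so far. Always $G\in\mathcal H$, and initially $|\mathcal H|\le n^{\Delta n}$. Let $d^*(x,y)$ be a most frequent value of $d_H(x,y)$ over $H\in\mathcal H$. An answer different from $d^*(x,y)$ at least halves $|\mathcal H|$.

In the next lemma, $\mathcal H$ and $d^*$ keep the values they have when the test starts.

**Lemma 4 (testing predictions).** For nonempty $Z,U\subseteq V$, there is a deterministic test that ends in one of two ways.

* *Success.* It has queried exactly the pairs in $Z\times U$. For all but at most $|U|/(4s)$ vertices $u\in U$, we have $d(c,u)=d^*(c,u)$ for every $c\in Z$.
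* *Failure.* The set $\mathcal H'$ of graphs that remain consistent satisfies $|\mathcal H'|\le|\mathcal H|/2$. The test has used at most $|Z|\,\delta^{-2}\ln(|\mathcal H|/|\mathcal H'|)$ queries.

*Proof.* For $H\in\mathcal H$ and nonempty $S\subseteq U$, let $e_H(S)$ be the fraction of $u\in S$ such that $d_H(c,u)\ne d^*(c,u)$ for some $c\in Z$.

Let $m=\lceil\log|U|\rceil$. Without making queries, we choose sets $U=S_m\supset\dots\supset S_0$ with $|S_{i-1}|=\lceil|S_i|/2\rceil$, so that $|S_0|=1$. Given $S_i$, (H1) and averaging over $H$ let us choose $S_{i-1}$ so that
$$e_H(S_{i-1})<e_H(S_i)-\delta \tag{1}$$
holds for at most an $e^{-\delta^2|S_i|}$ fraction of the graphs $H\in\mathcal H$.

For $i=0,1,\dots,m$, query the pairs in $Z\times S_i$ that the test has not yet queried, and declare failure if $e_G(S_i)>i\delta$. If failure is never declared, then $e_G(U)\le m\delta\le1/(4s)$, which is success.

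Suppose failure is declared at step $i$. At most $|Z||S_i|$ queries were made. Some answer differed from its prediction, so $|\mathcal H'|\le|\mathcal H|/2$. If $i=0$, the query bound follows from $\delta^{-2}\ln2\ge1$. If $i\ge1$, every $H\in\mathcal H'$ has $e_H(S_{i-1})\le(i-1)\delta$ and $e_H(S_i)>i\delta$, so it satisfies (1). Hence $\ln(|\mathcal H|/|\mathcal H'|)\ge\delta^2|S_i|$, as required. ∎

All our tests will have $|Z|\le M$, for a fixed $M=\Theta(s\Delta^\ell\log n)$. Since $\mathcal H$ only shrinks, the logarithms telescope. So **all failed tests in the entire algorithm** cost at most
$$M\delta^{-2}\Delta n\ln n \tag{2}$$
queries together. This is $n$ times a small quantity. From now on, our query counts exclude failed tests.

### 2.3 Localizing edges

**Lemma 5.** Let $r\in V$, and let $j\ge0$ be an integer such that every vertex at distance less than $j$ from $r$ is solved. Let $\lambda\ge\max(\ell,3j/\ell)$, and let a set $U_0\subseteq B(r,j+\lambda)$ be given. Using a small multiple of $|U_0|$ queries, we can find a graph $F$ on $U_0$ such that

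1. every edge of $G[U_0]$ is an edge of $F$;
2. every edge $uv$ of $F$ satisfies $d(u,v)\le6\lambda$.

*Proof.* The set $W=B(r,j)$ is known, together with the distances from $r$ to its vertices. For $c\in W$ and $u\in V$ define
$$\phi(c,u)=d(c,u)+(1-3/\ell)\,d(r,c).$$
Define $\phi^*$ in the same way, with $d^*(c,u)$ in place of $d(c,u)$.

Call $a\in W$ *shallow* if $d(r,a)\le j-\ell$. For shallow $a$, every vertex of $B(a,\ell-1)$ is solved. So the ball $B(a,\ell)$ is known, and it lies in $W$.

Start with no edges in $F$, and apply the following procedure to $U=U_0$. It does nothing if $U$ is empty.

**Split$(U)$.**

1. Compute the current predictions, and obtain $A\ni r$ from Lemma 3 applied to $\phi^*$. Let $Z$ be the union of $A$ and the balls $B(a,\ell)$ over shallow $a\in A$. Then $|Z|\le2\Delta^\ell|A|\le M$.
2. Run the test of Lemma 4 on $Z$ and $U$. If it fails, return to step 1.
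3. For every $a\in A$, add to $F$ all pairs inside $U\cap B(a,3\lambda)$.
4. Put $g(u)=\min_{a\in A}\phi(a,u)$. For every $c\in Z$, call Split on
$$U_c=\{u\in U:\phi(c,u)<g(u)\}.$$

Each failure halves $\mathcal H$, so step 2 eventually succeeds. It then supplies all the distances needed in steps 3 and 4.

*Cost.* A vertex of $U_c$ either has a wrong prediction or is counted in Lemma 3. Hence $|U_c|\le|U|/(2s)$, and all sets at recursion depth $k$ are empty. The sets at depth $i$ have total size at most $|U_0|(M/2s)^i$. So the number of queries is at most
$$|U_0|\cdot M\sum_{i<k}(M/2s)^i.$$
Since $M/2s=O(\Delta^\ell\log n)$, this is a small multiple of $|U_0|$.

*Correctness.* Property 2 is immediate from step 3. For property 1, it suffices to show that each edge $uv$ of $G[U]$ is either added in step 3 or contained in some $U_c$. Choose $a\in A$ with $\phi(a,u)=g(u)$.

Suppose $a$ is not shallow. Since $r\in A$, we have $\phi(a,u)\le d(r,u)\le j+\lambda$. Therefore
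$$d(a,u)\le j+\lambda-(1-3/\ell)(j-\ell)=\lambda+\ell+3j/\ell-3\le3\lambda-3.$$
So $u,v\in B(a,3\lambda)$, and the edge is added. The same conclusion holds if $d(a,u)<\ell$.

In the remaining case, $a$ is shallow and $d(a,u)\ge\ell$. Let $c$ be the vertex at distance $\ell$ from $a$ on a shortest path from $a$ to $u$. Then $c\in Z$, and
$$\phi(c,u)\le\phi(a,u)-\ell+(1-3/\ell)\ell=g(u)-3.$$
Both $\phi(c,\cdot)$ and $g$ change by at most 1 along an edge, so $\phi(c,v)\le g(v)-1$. Thus $u,v\in U_c$. ∎

### 2.4 Recursion on the radius

The procedure Grow$(r,R)$ is called with $R$ a power of two. At the time of the call, the ball $B(r,2R)$ and the distances from $r$ to its vertices are known. The procedure solves every vertex of $B(r,R)$. It chooses the radii of recursive calls by a ball-growing argument in the style of Awerbuch and Peleg [AP].

**Grow$(r,R)$.** If $R\le\ell^2$, query all pairs in $B(r,2R)$ and return.

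Otherwise put $w=4R/\ell$, and put $\rho_i=64^iw$ for $0\le i<k$. These are powers of two with $w\le\rho_i\le R/16$. For $j=0,w,2w,\dots,R$, perform the following stage.

1. For each $i<k$, apply Lemma 5 with $\lambda=2\rho_i$ and $U_0=B(r,j+2\rho_i)$. Call the resulting graph $F_i$.
2. While some vertex $y$ with $d(r,y)<j+w$ is unsolved, do the following.
   * For $i=0,1,\dots$, run *search $i$*, stopping at the first search that completes. Search $i$ begins by examining $y$. Examining a vertex $x$ means querying $d(y,x)$. Whenever an examined vertex lies in $B(y,\rho_i)$, the search also examines all its unexamined $F_i$-neighbours. The search is abandoned if it would examine more than $s^{i+1}$ vertices.
   * If search $i$ is the one that completed, call Grow$(y,\rho_i/2)$.

**Correctness.** We use induction on $R$. The case $R\le\ell^2$ is clear, since all neighbours of $B(r,R)$ lie in $B(r,2R)$.

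For larger $R$, the invariant is that at the start of stage $j$, all vertices at distance less than $j$ from $r$ are solved. Lemma 5 then applies, because $w\ge\max(\ell,3j/\ell)$. Its input set is known, because $j+2\rho_i\le2R$.

Since $s^k\ge n$, some search with $i<k$ completes. We have $B(y,\rho_i)\subseteq B(r,j+2\rho_i)$, so $F_i$ contains every edge of $G$ inside $B(y,\rho_i)$. A completed search therefore finds this whole ball, with its distances from $y$. This is what the recursive call requires.

By induction, that call solves $y$. So the loop terminates and establishes the invariant for $j+w$. After the last stage, all of $B(r,R)$ is solved.

**Proof of Theorem 1.** Choose any vertex $r$ and query its distance to all vertices. Call Grow$(r,R)$, where $R$ is the least power of two with $R\ge n$. This solves every vertex. It remains to count queries.

Apart from its searches and recursive calls, a call Grow$(r,R)$ costs a small multiple of $|B(r,2R)|$. In the base case this holds because $|B(r,2R)|\le2\Delta^{2\ell^2}$. In the other case it holds because Lemma 5 is applied at most $k\ell$ times.

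Consider a recursive call Grow$(y,R')$, where $R'=\rho_i/2$. We claim that
$$|B(y,R'/2)|\ge s^i.$$
This is trivial for $i=0$. If $i\ge1$, search $i-1$ was abandoned, so it reached more than $s^i$ vertices. Edges of $F_{i-1}$ join vertices at distance at most $12\rho_{i-1}$. So all the vertices reached lie within distance $13\rho_{i-1}\le\rho_i/4=R'/2$ of $y$, which proves the claim.

Search $i$ completed, so $|B(y,2R')|\le s^{i+1}$. The searches from $y$ cost at most $ks^{i+1}$ queries, and we charge them to this call. By the claim, the total charged to the call is a small multiple of $|B(y,R'/2)|$.

Now fix $R'$, and consider all recursive calls of radius $R'$ in the entire execution. Radii strictly decrease in the recursion, so each of these calls finishes before the root of the next one is chosen. That root is unsolved when chosen, so it is at distance more than $R'$ from the roots of all earlier such calls. The balls $B(y,R'/2)$ of these calls are therefore pairwise disjoint, and their sizes sum to at most $n$.

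There are $O(\log n)$ possible radii. Adding the initial call and the cost (2) of failed tests gives $n^{1+O(1/k)}$ queries. ∎

## 3. The lower bound

As observed in [KMZ], a query $(x,y)$ detects an added edge $ab$ only if $d(x,a)+1+d(b,y)<d(x,y)$, up to swapping $a$ and $b$. This requires $b$ to be closer to $y$ than $a$ is, by at least 2.

We build a graph with a symmetric random walk on a set $T$ of *terminals*. For every vertex $y$ and every starting terminal, one move of the walk will be very unlikely to decrease the distance to $y$ by 2 or more.

Say that $f:T\to\mathbb Z\cup\{\infty\}$ *drops* on a move $b\to b'$ if $f(b')$ is finite and $f(b)>f(b')+1$.

**Proposition 6.** For every integer $k\ge2$ there are a connected graph $G_0$ of maximum degree 3, a set $T$ of pairwise non-adjacent vertices of degree 2, and a symmetric Markov chain on $T$ that never stays in place, with the following properties.

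1. $G_0$ has $2^{O(k^4)}$ vertices and diameter $k^{O(1)}$.
2. For every vertex $v$ of $G_0$ and every $b\in T$, the function $d_{G_0}(v,\cdot)$ drops on a random move from $b$ with probability at most $k^{O(1)}2^{-k}$.

We prove this in Sections 3.1–3.3 and deduce Theorem 2 in Section 3.4.

### 3.1 The walk

Put $\kappa=2(k+3)$ and $t=512k\kappa^2$. On the cycle $\mathbb Z_{8\kappa}$, consider the four arcs
$$I_j=\{2\kappa j,\dots,2\kappa j+4\kappa-1\},\qquad j=0,1,2,3.$$
The arcs $I_0,I_2$ are complementary, and so are $I_1,I_3$.

We use a variant of the lamplighter walk. A *state* is a triple $(x,\alpha_0,\alpha_1)$, consisting of a position $x\in\mathbb Z_{8\kappa}$ and two lamps $\alpha_0,\alpha_1\in\{0,1\}^k$. Let $\Omega$ be the set of states.

A *step* adds a uniform sign to $x$. If it crosses between $I_0$ and $I_2$, the lamp $\alpha_0$ is resampled uniformly. If it crosses between $I_1$ and $I_3$, the lamp $\alpha_1$ is resampled uniformly. Nothing else changes.

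A *cell* is a set of states of the form
$$C=\{x\in I_j,\ \alpha_{j\bmod2}=\beta\},\qquad \beta\in\{0,1\}^k.$$
There are $2^{k+2}$ cells, and each state lies in exactly two. A step can enter or leave $C$ only by crossing the boundary of $I_j$, which resamples the relevant lamp. So from any state outside $C$, a step enters $C$ with probability at most $2^{-k}$.

Define $\sigma_C:\Omega\to\{0,\dots,\kappa\}$ by
$$\sigma_C=\begin{cases}\max\{0,\ \kappa-\operatorname{dist}(x,\mathbb Z_{8\kappa}\setminus I_j)\}&\text{on }C,\\ \kappa&\text{outside }C,\end{cases}$$
where dist is distance on the cycle. This function changes by at most 1 in any step. The middle halves of the four arcs cover the cycle, so
$$\min_C\sigma_C\equiv0. \tag{3}$$

Let $T=\Omega^t\times\{0,1\}^k$. A terminal $b\in T$ consists of states $b_1,\dots,b_t$ and a *tag* in $\{0,1\}^k$. Note that $\log|T|=O(k^4)$.

A *move* makes an independent step in each of the $t$ states and resamples the tag uniformly. The transition probabilities are symmetric, and a move never stays in place. A function $T\to\mathbb Z$ is *Lipschitz* if it changes by at most 1 in every possible move.

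For $0\le i\le t$, a *box of level $i$* is a set $\{b\in T:b_1\in C_1,\dots,b_i\in C_i\}$, where $C_1,\dots,C_i$ are cells. A box of level $t$ is *full*. Two terminals are *compatible* if they lie in a common full box.

Let $\psi(a,b)$ be the sum over $i$ of the squared cyclic distance between the positions of $a_i$ and $b_i$. Thus $0\le\psi\le16\kappa^2t$.

For $a\in T$, call a move $b\to b'$ *$a$-typical* if:

* **(T1)** every box containing both $a$ and $b'$ also contains $b$;
* **(T2)** if $a$ and $b$ are compatible, then $\psi(a,b')\ge\psi(a,b)+t/2$;
* **(T3)** $a$ and $b'$ have different tags.

**Lemma 7.** For all $a,b\in T$, a random move from $b$ fails to be $a$-typical with probability at most $\eta=(2t+2)2^{-k}$.

*Proof.* If (T1) fails, then for some $i$ the $i$th state enters one of the two cells containing $a_i$. This has probability at most $2t\,2^{-k}$. Condition (T3) fails with probability $2^{-k}$.

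For (T2), suppose $a$ and $b$ are compatible. Then the cyclic distances $\delta_i$ between their positions are at most $4\kappa-1$. After the move, the squared distances are $(\delta_i+\varepsilon_i)^2$, for independent uniform signs $\varepsilon_i$. So $\psi$ changes by $t+2\sum_i\delta_i\varepsilon_i$. By (H2), this is less than $t/2$ with probability at most $e^{-t/(512\kappa^2)}=e^{-k}$. ∎

Call a function $T\to\mathbb Z\cup\{\infty\}$ *tame* if, for some $a\in T$, it drops on no $a$-typical move. Adding a constant preserves tameness. Write $g[Y]$ for the function equal to $g$ on $Y$ and to $\infty$ outside $Y$.

In each full box $X$, fix a terminal $a_X$, and divide $X$ into layers
$$X_p=\{b\in X:\lfloor2\psi(a_X,b)/t\rfloor=p\},\qquad 0\le p\le32\kappa^2.$$
Write $X_{<p}$ and $X_{\le p}$ for the corresponding unions of layers.

**Lemma 8.** If $g$ is Lipschitz, then $g[Y]$ is tame in each of the following cases:

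1. $Y$ is a box;
2. $X_{<p}\subseteq Y\subseteq X_{\le p}$ for some full box $X$ and some $p$;
3. all terminals in $Y$ have the same tag.

*Proof.* It suffices to find $a$ such that every $a$-typical move ending in $Y$ also starts in $Y$.

In case 1, take any $a\in Y$ and use (T1). In case 2, take $a=a_X$. By (T1) the move starts in $X$. By (T2) it starts in a strictly lower layer than it ends in, hence in $X_{<p}$. In case 3, take $a$ with the common tag. By (T3), no $a$-typical move ends in $Y$. ∎

### 3.2 A tree of tame functions

We now split the zero function repeatedly until we reach functions that are finite at a single terminal, keeping every intermediate function tame.

**Lemma 9.** There is a rooted binary tree $K$ of depth $O(k^4)$ whose nodes $u$ carry labels $h_u:T\to\mathbb Z_{\ge0}\cup\{\infty\}$, with all finite values $O(k^4)$, such that:

* **(a)** The root label is identically zero. The label of each internal node is the pointwise minimum of the labels of its children.
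* **(b)** Each leaf $u$ either has a label that is finite at no more than one terminal, or is a *return leaf*. A return leaf has a proper ancestor $u'$ with $h_u=h_{u'}+2d_K(u,u')$.
* **(c)** Every label is tame. Moreover, it either has the form $g[X]$ with $g$ Lipschitz and $X$ a box, or is finite only inside a single full box.

*Proof.* To attach a *fan* to a node means to make that node the root of a complete binary tree with specified leaf labels. Each inner node of the fan gets the minimum of the labels below it.

**Phase 1: reaching full boxes.** A node of *type* $(X,g,c)$ has label $(c+g)[X]$. Here $X$ is a box, $g:T\to\{0,\dots,\kappa\}$ is Lipschitz, and $c\ge0$ is an integer. The root has type $(T,0,0)$.

Suppose $X$ has level $i<t$. For each cell $C$, put
$$g_C(b)=\max\{g(b),\sigma_C(b_{i+1})\},\qquad X^C=\{b\in X:b_{i+1}\in C\}.$$
Attach a fan of depth $k+2$ whose leaves have the labels $(c+g_C)[X]$. By (3), their minimum is $(c+g)[X]$, as required.

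Since $g_C\le\kappa$ everywhere and $g_C=\kappa$ on $X\setminus X^C$, we have
$$(c+g_C)[X]=\min\big\{(c+g_C)[X^C],\ (c+\kappa)[X]\big\}.$$
Accordingly, give the fan leaf for $C$ two children.

* The *advancing child* has type $(X^C,g_C,c)$.
* The *resetting child* has label $(c+\kappa)[X]$. If $g\not\equiv0$, it has type $(X,0,c+\kappa)$. If $g\equiv0$, it is a return leaf. This is valid because the node of type $(X,0,c)$ lies exactly $k+3=\kappa/2$ edges above it.

Continue from every typed node whose box is not full.

A downward path advances at most $t$ times, and a second consecutive reset ends it. So Phase 1 has depth $O(tk)=O(k^4)$, and its finite label values are $O(t\kappa)=O(k^4)$. Minima and maxima of Lipschitz functions are Lipschitz. Hence every label so far is a Lipschitz function restricted to a box, and is tame by Lemma 8(1).

**Phase 2: peeling a full box.** Consider a node of type $(X,g,c)$ with $X$ full, and put $f=c+g$. Its label is $f[X_{\le p}]$ with $p=32\kappa^2$. Let $X_{p,z}$ be the set of terminals in $X_p$ with tag $z$.

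To expand a node labelled $f[X_{\le p}]$, attach a fan of depth $k$ with leaf labels
$$f[X_{<p}\cup X_{p,z}],\qquad z\in\{0,1\}^k.$$
Give the fan leaf for $z$ two children, labelled $f[X_{<p}]$ and $f[X_{p,z}]$.

Expand the first child in the same way, with $p-1$ in place of $p$. If $p=0$, its label is identically $\infty$ and it is a leaf. Below the second child, repeatedly split $X_{p,z}$ into halves, restricting $f$ to each half, until at most one terminal remains.

All these labels are finite only inside $X$, and they are tame by Lemma 8(2) and 8(3). Phase 2 has depth at most $(32\kappa^2+1)(k+1)+\lceil\log|T|\rceil=O(k^4)$. ∎

A *port* of a terminal $b$ is a leaf of $K$ whose label is finite exactly at $b$. For $v\in K$ and $b\in T$, define
$$f_v(b)=\min_{u\in K}\big\{d_K(v,u)+h_u(b)-\operatorname{depth}(u)\big\}. \tag{4}$$
This is finite, because the root label is finite. We count a node among its own ancestors.

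**Lemma 10.** The minimum in (4) is attained at an ancestor of $v$. It is also attained at a port of $b$.

*Proof.* Replace a minimizer $u$ by the lowest common ancestor of $u$ and $v$. This leaves $d_K(v,u)-\operatorname{depth}(u)$ unchanged, and by (a) it does not increase $h_u(b)$. The first claim follows.

For the second claim, choose a minimizer $u$ with $h_u(b)$ as small as possible and, subject to this, as deep as possible. If $u$ were internal, one of its children would have the same label value at $b$. That child would also be a minimizer, which contradicts the choice of $u$. So $u$ is a leaf.

Suppose $u$ is a return leaf, with its ancestor $u'$ at distance $i\ge1$. Passing to $u'$ increases the distance term by at most $i$, decreases the depth by $i$, and decreases the label by $2i$. So $u'$ is a minimizer with a smaller label value, again a contradiction. Hence $u$ is a port of $b$. ∎

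### 3.3 The graph $G_0$: proof of Proposition 6

Choose an integer $q=O(k^4)$ that is at least the depth of $K$, at least every finite label value, and at least $\log(|K|+|T|)$. Put $R=3200\,q\kappa^2t$.

Start with $K$ and, for each terminal $a$, a separate complete binary tree $S_a$ of depth $q$ with root $a$. Join these trees by internally disjoint paths, called *links*.

* For each port $p$ of $a$, a *port link* joins $p$ to a leaf of $S_a$. Its length is $R+h_p(a)-\operatorname{depth}(p)$.
* For each pair of distinct compatible terminals $a,b$, a *direct link* joins a leaf of $S_a$ to a leaf of $S_b$. Its length is $\frac32R+4q\,\psi(a,b)$.

There are enough leaves to use each at most once. The resulting graph $G_0$ has maximum degree 3. Its terminals have degree 2 and are pairwise non-adjacent. It is connected, because every terminal has a port by Lemma 10.

Each of the trees has diameter at most $2q\le0.01R$. Port links have lengths in $[0.99R,1.01R]$, and direct links have lengths in $[1.5R,1.52R]$. So $G_0$ has diameter $O(R)=k^{O(1)}$ and has $2^{O(k^4)}$ vertices. This proves property 1.

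For property 2, write $d=d_{G_0}$. We show that, on $T$, every function $d(v,\cdot)$ is a minimum of at most $2(q+1)$ tame functions.

**Case 1: $v\in K$.** Each terminal $b$ can be reached through one port link by a path of length at most $1.03R$. A path using two or more links has length at least $1.98R$. So a shortest path uses exactly one link, and the second claim of Lemma 10 gives
$$d(v,b)=R+q+f_v(b).$$
By the first claim of Lemma 10, this is a minimum of at most $q+1$ shifted labels. Each of them is tame.

**Case 2: $v\in S_a$.** We first describe the distances from $v$ to the terminals.

* We have $d(v,a)\le q$.
* If $b\ne a$ is compatible with $a$, the direct link gives a path of length at most $1.54R$. This is shorter than any path with two links. Hence
$$d(v,b)=\tfrac32R+4q\,\psi(a,b)+\theta_b,\qquad q\le\theta_b\le3q.$$
* If $b$ is incompatible with $a$, at least two links are needed, so $d(v,b)\ge1.98R$. Two port links give a path of length at most $2.05R$. Every other kind of path uses two direct links or at least three links, and has length at least $2.97R$. By Lemma 10,
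$$d(v,b)=\min_{p\text{ a port of }a}\{c_p+f_p(b)\}, \tag{5}$$
where the constants $c_p$ do not depend on $b$.

We claim that $d(v,\cdot)$ drops on no $a$-typical move $b\to b'$, and so is tame.

If $b$ is compatible with $a$, including the case $b=a$, then (T2) gives $\psi(a,b')\ge\psi(a,b)+1$. The description above then gives $d(v,b')>d(v,b)$, whether or not $b'$ is compatible with $a$.

Suppose $b$ is incompatible with $a$. By (T1), so is $b'$. Thus (5) applies to both. Let $p$ attain the minimum in (5) for $b'$. By Lemma 10, let $u$ be an ancestor of $p$ attaining the minimum that defines $f_p(b')$.

The label $h_u$ is finite at $b'$. It is also finite at $a$, since $h_u(a)\le h_p(a)$. As $a$ and $b'$ are incompatible, Lemma 9(c) shows that $h_u=g[X]$, with $g$ Lipschitz and $X$ a box containing both. By (T1), $b\in X$, so $h_u(b)\le h_u(b')+1$. Using the same $p$ and $u$ for $b$ gives $d(v,b)\le d(v,b')+1$. This proves the claim.

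**Case 3: $v$ is interior to a link.** A path from $v$ to a terminal passes through one of the ends $v_1,v_2$ of the link. So, on $T$, the function $d(v,\cdot)$ is the minimum of shifts of $d(v_1,\cdot)$ and $d(v_2,\cdot)$. Cases 1 and 2 apply to these.

Finally, if a minimum of functions drops on $b\to b'$, then so does a function attaining the minimum at $b'$. By Lemma 7 and a union bound, $d(v,\cdot)$ drops on a random move from any given terminal with probability at most
$$\varepsilon:=2(q+1)\eta=k^{O(1)}2^{-k}.$$
This proves Proposition 6. ∎

### 3.4 Proof of Theorem 2

**The graph.** Take $k=\lfloor c_0(\log n)^{1/4}\rfloor$, with $c_0>0$ small enough that $G_0$ has at most $\sqrt n$ vertices. Put
$$\Lambda=\operatorname{diam}(G_0)+2\lceil\log n\rceil+2=k^{O(1)}.$$

For a power of two $N$, join each terminal $a$ by an edge to the root of a new complete binary tree with $N$ leaves. Call the resulting graph $G_1$. From each new leaf, hang a path of $\Lambda$ new vertices, called a *tail*. Name the far ends of the tails below $a$ as $(a,1),\dots,(a,N)$, and call them *tips*.

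Choose $N$ as large as possible subject to having at most $n$ vertices in total. For large $n$ we then have
$$N\ge2,\qquad N|T|=\Omega(n/\Lambda),\qquad \operatorname{diam}(G_1)\le\Lambda.$$
Lengthen one tail of index $N$ until there are exactly $n$ vertices. This is $G^*$. It is connected and has maximum degree 3. Distances between vertices of $G_0$ are unchanged. Write $d=d_{G^*}$.

**The random edge.** Choose $m\in\{1,\dots,N-1\}$ and $a\in T$ uniformly and independently, and make a random move $a\to b$. Let $e$ join the tips $\alpha=(a,m)$ and $\beta=(b,m)$. Because the chain is symmetric, $(\alpha,\beta)$ and $(\beta,\alpha)$ have the same distribution.

**One query.** Fix vertices $x,y$. If adding $e$ changes their distance, then, possibly after swapping $\alpha$ and $\beta$,
$$d(x,\alpha)+1+d(\beta,y)<d(x,y). \tag{6}$$

Let $\tau(\cdot)$ denote distance to $G_1$. The right side of (6) is at most $\tau(x)+\tau(y)+\Lambda$. If $x$ is not on the tail of $\alpha$ and $y$ is not on the tail of $\beta$, the left side exceeds $\tau(x)+\tau(y)+2\Lambda$, which is impossible.

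There are thus four symmetric cases. It suffices to bound the probability that (6) holds and $x$ lies on the tail of $\alpha$.

By the triangle inequality, (6) implies $d(\alpha,y)>d(\beta,y)+1$. Let $v$ be the vertex of $G_0$ nearest to $y$, and let $D=d(\alpha,a)=d(\beta,b)$. If $v\ne b$, then
$$d(\alpha,y)\le D+d(a,v)+d(v,y),\qquad d(\beta,y)=D+d(b,v)+d(v,y).$$
It follows that $d(v,a)>d(v,b)+1$. This also holds if $v=b$, since $a$ and $b$ are distinct and non-adjacent. So $d(v,\cdot)$ drops on the move $a\to b$.

The vertex $v$ depends only on $y$. The vertex $x$ lies on the tail of $\alpha$ with probability at most $1/((N-1)|T|)$. Given $\alpha$, a drop has probability at most $\varepsilon$ by Proposition 6. Therefore, for large $n$,
$$\Pr_e\big[d_{G^*+e}(x,y)\ne d_{G^*}(x,y)\big]\le\frac{4\varepsilon}{(N-1)|T|}\le\frac{k^{O(1)}2^{-k}}{n}\le\frac{2^{-k/2}}n.$$
This proves the first assertion of Theorem 2, with $c=c_0/3$.

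**Adaptive algorithms.** Run an algorithm on $G^*$ and on $G^*+e$, using the same random bits. For verification, let the given graph be $G^*$ in both runs. Suppose the run on $G^*$ makes $Q$ queries in expectation.

That run is independent of $e$, and the two runs coincide unless $e$ changes the answer to one of its queries. So they differ with probability at most $Q\,2^{-k/2}/n$. The correct outputs for the two inputs are different. Success probability $2/3$ on both therefore forces the runs to differ with probability at least $1/3$. Hence $Q\ge\frac13n\,2^{k/2}$. ∎

The same argument covers a shortest-path oracle. On $G^*+e$, let the oracle return the same path as on $G^*$ whenever the distance is unchanged.

## 4. Conclusion

For every constant $\Delta\ge3$, both the deterministic and the randomized query complexity of reconstruction lie between
$$n\cdot2^{\Omega((\log n)^{1/4})}\qquad\text{and}\qquad n\cdot2^{O(\log n/\log\log n)}.$$
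It remains open to determine the subpolynomial factor, and to achieve $n^{1+o(1)}$ queries in polynomial time.
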